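# Strong feedback stabilization of the bilinear Schrödinger equation at an eigenstate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stabilization of an eigenstate of a Schrödinger equation with discrete spectrum by a scalar bilinear control. Lyapunov methods meet two difficulties: part of the wave function may be invisible to the feedback, and part of it may escape towards high energies. The known nonlocal results are therefore either practical, or weak and semi-global. We construct a time-invariant Lipschitz feedback of arbitrarily small amplitude that makes the eigenstate asymptotically stable, with an open and dense basin, both in the $L^2$ norm and in the graph norm of the Hamiltonian. The usual coupling and non-resonance conditions are needed for a single constant input, which does not have to be zero or small. The result covers the particle in a square well under a uniform field, and generic dipole moments on any smooth bounded domain. The construction perturbs the feedback by a weak norm of the state, an idea coming from output feedback at unobservable targets, and uses this perturbation as a slow clock.

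## 1 Introduction

Driving a system to one of its stationary states is a basic task of quantum control. Let $\mathcal H$ be an infinite-dimensional complex Hilbert space with unit sphere $S$. Let $H_0$ be self-adjoint with compact resolvent, and let $H_1$ be self-adjoint and bounded. Consider
$$
i\dot\psi=(H_0+uH_1)\psi,\qquad \psi\in S,\quad u\in\mathbb R. \tag{1.1}
$$
Let $\varphi\in S$ be an eigenvector of $H_0$ for a simple eigenvalue. The target is the circle $\mathcal T=\{e^{i\theta}\varphi:\theta\in\mathbb R\}$.

Set $X_0=\mathcal H$, and let $X_1$ be the domain of $H_0$ with its graph norm. For $s\in\{0,1\}$, write $\|\cdot\|_s$ for the norm of $X_s$ and $d_s$ for the distance to $\mathcal T$ in this norm. In the model case, $H_0=-\Delta+V$ on a smooth bounded domain with Dirichlet conditions, and $H_1$ is the multiplication by a dipole moment $W$. Then $X_0=L^2$ and $X_1=H^2\cap H^1_0$.

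**Definition 1.1 (Strong stabilization).** A *feedback* is a map $U:S\to\mathbb R$ that is Lipschitz for the norm of $\mathcal H$, invariant under $\psi\mapsto e^{i\theta}\psi$, and zero on $\mathcal T$. It stabilizes $\mathcal T$ *strongly in $X_s$* if the solutions of (1.1) with $u=U(\psi)$ starting in $S\cap X_s$ satisfy the following.

1. They belong to $C^0(\mathbb R_+,X_s)$.
2. For all $R>0$ there is $r>0$ such that $d_s(\psi(0))<r$ implies $d_s(\psi(t))<R$ for all $t\ge0$.
3. The *basin*, that is, the set of initial states for which $d_s(\psi(t))\to0$, is a neighborhood of $\mathcal T$ in $S\cap X_s$.

The stabilization is *almost global* if the basin is open and dense in $S\cap X_s$.

In finite dimension, such feedbacks are obtained from a Lyapunov function and LaSalle's invariance principle [19, 5]. In infinite dimension, this principle requires precompact trajectories. As already seen by Ball and Slemrod [3], one is in general left with weak convergence. Compactness has been recovered for vibrating systems whose control operator is diagonal [14], but this structure is not available in (1.1), where the control has to couple the modes.

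Two types of nonlocal results are known for the Schrödinger equation. The first is *practical* stabilization: the feedback depends on a prescribed accuracy, and the state reaches the target only up to this accuracy. It is due to Beauchard and Mirrahimi for the square well [6] and to Mirrahimi for decaying potentials [18].

The second is *weak semi-global* stabilization. Building on Nersesyan [21], Beauchard and Nersesyan [7] prove weak $H^2$ convergence to the ground state, under coupling and non-resonance conditions at $u=0$ (see also [20]). This implies norm convergence in weaker spaces. However, the data must lie in $H^2$, the feedback is tuned to the initial state, and the square well is excluded.

Stabilization in the norm of the state space has been obtained in one space dimension when the linearized system is controllable, for that linearized system [13] and locally for the bilinear one [22]. To our knowledge, strong almost global stabilization has remained open, in $L^2$ as well as in $H^2$, both under the conditions of [7] and for the square well. Theorem 4.2 settles these cases together, under a weaker assumption than that of [7].

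Our starting point comes from another problem. To stabilize a finite-dimensional system by output feedback at an unobservable target, Brivadis, Gauthier, Sacchelli and Serres [10] embed it into a bilinear unitary system. That system is unobservable for $u=0$ and observable for small nonzero constant inputs. They add to the feedback a small multiple of the squared *weak norm* of the deviation from the target, which removes the singularity and yields weak convergence in the Hilbert space.

Equation (1.1) is already bilinear and unitary, and it has the same kind of singularity. We use the same perturbation with two changes. First, the weights of the weak norm decay so fast that singular inputs may accumulate at $0$. Second, the perturbation is made strictly decreasing along trajectories, and the feedback gain is scheduled on it. The system then crosses its resonances slowly enough for no mass to escape.

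Several other ingredients are borrowed. Defining a bias implicitly from the state goes back to [12, 5, 6]. Correcting a conserved quantity into a strict Lyapunov function is in the spirit of [15]. Population transfer by small resonant controls is studied in [11], averaging with passage through resonances originates in [1], and energy bounds in terms of the variation of the control appear in [9].

**Content.** Section 2 explains what cannot be expected from a feedback. Section 3 presents the square well. The main result is stated, and the feedback is constructed, in Section 4. The result is proved in Section 5 and applied in Section 6.

**Notations.** The inner product of $\mathcal H$ is linear in its first argument, and $\|\cdot\|=\|\cdot\|_0$. Solutions of (1.1) are mild solutions. We set $H(\gamma)=H_0+\gamma H_1$. For a function $F(\psi,\gamma)$, we denote by $d_\psi F$ its real differential in $\psi$, and we set
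$$
\mathcal DF=\frac{d}{dt}\Big|_{t=0}F(e^{-itH(\gamma)}\psi,\gamma),\qquad \mathcal GF=d_\psi F\cdot(-iH_1\psi).
$$
If $u$ is continuous, Duhamel's formula gives $\psi(t+h)=e^{-ihH(\gamma)}\psi(t)-ih(u(t)-\gamma)H_1\psi(t)+o(h)$. Hence, if $F$ is $C^1$ and $\mathcal DF$ exists, then for each fixed $\gamma$,
$$
\frac{d}{dt}F(\psi(t),\gamma)=\mathcal DF+(u(t)-\gamma)\,\mathcal GF. \tag{1.2}
$$

## 2 Necessary restrictions

Definition 1.1 asks neither for a global basin nor for a rate of convergence. Both omissions are forced. The first statement is a version of a classical topological obstruction (see [8]).

**Proposition 2.1.** *If a feedback stabilizes $\mathcal T$ strongly in $X_0$, then every two-dimensional complex subspace of $\mathcal H$ contains a unit vector outside the basin.*

*Proof.* The closed-loop system induces a continuous flow on the projective space of $\mathcal H$. Suppose that the basin contains a projective line $\ell$. By stability and compactness of $\ell$, the flow at some time maps $\ell$ into $\{\langle\psi,\varphi\rangle\neq0\}$. The tautological line bundle is trivial over this set, since it has the section $\psi/\langle\psi,\varphi\rangle$. By homotopy invariance it is trivial over $\ell$. But its restriction to $\ell$ is the Hopf bundle, a contradiction. ∎

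**Proposition 2.2.** *Let $U$ be a feedback, $T>0$ and $c\in(0,1)$. Let $(e_N)$ be an orthonormal sequence in $\varphi^\perp$, and let $\psi_N$ be the closed-loop solution starting from $c\varphi+\sqrt{1-c^2}\,e_N$. Then $\limsup_N|\langle\psi_N(T),\varphi\rangle|\le c$.*

*Proof.* Let $\mathcal U_N$ be the propagator over $[0,T]$ for the control $U(\psi_N(\cdot))$. The states reached at time $T$ from a given state with uniformly bounded controls form a precompact set [2, Theorem 3.6]. Applied to the time-reversed equation, this shows that $(\mathcal U_N^*\varphi)$ is precompact. Hence $\langle \mathcal U_Ne_N,\varphi\rangle\to0$. ∎

## 3 An illustrative example

A particle in an infinite square well, driven by a uniform field, is described by
$$
i\partial_t\psi=-\partial_x^2\psi+u(t)\left(x-\tfrac12\right)\psi,\qquad \psi(t,0)=\psi(t,1)=0. \tag{3.1}
$$
The natural Lyapunov feedback is $u=\operatorname{Im}(\langle H_1\psi,\varphi\rangle\langle\varphi,\psi\rangle)$, which gives $\frac d{dt}|\langle\psi,\varphi\rangle|^2=2u^2$. It sees the other modes only through the output $\langle H_1\psi,\varphi\rangle$.

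For $u=0$, this output vanishes on every solution having the same parity as $\varphi$ about $x=\frac12$. Half of the modes are thus unobservable at the target, and the linearized system is not controllable. In addition, the spectrum is resonant. For instance $4^2-1^2=8^2-7^2$, so a field that moves mass from the fourth level to the first may also move mass from the seventh to the eighth.

**Theorem 3.1.** *For every eigenstate of (3.1) and every $\delta>0$, there is a feedback with values in $[0,\delta]$ that stabilizes this eigenstate strongly and almost globally, both in $L^2(0,1)$ and in $H^2\cap H^1_0(0,1)$.*

This theorem is deduced from the general result in Section 6.1.

## 4 A weak-norm perturbation of the feedback

### 4.1 Spectral framework and statement of the main result

By the Rellich–Kato theorem [16, Chapter VII, Theorem 3.9], there are real-analytic maps $\lambda_j:\mathbb R\to\mathbb R$ and $\varphi_j:\mathbb R\to\mathcal H$, $j\ge0$, such that $(\varphi_j(\gamma))_j$ is an orthonormal basis of eigenvectors of $H(\gamma)$ with eigenvalues $\lambda_j(\gamma)$. We label them so that $\varphi_0(0)=\varphi$. The eigenvalues are not assumed to be ordered. Since $|\lambda_j'|\le\|H_1\|$,
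$$
|\lambda_j(\gamma)|\to\infty\quad\text{as }j\to\infty,\ \text{uniformly for bounded }\gamma. \tag{4.1}
$$
Set
$$
\omega_j=\lambda_j-\lambda_0,\qquad b_j=\langle H_1\varphi_0,\varphi_j\rangle .
$$

**Assumption 4.1 (One regular constant input).** There exists $\gamma^\star\in\mathbb R$ such that, for all $j\ge1$,

* (a) $b_j(\gamma^\star)\ne0$;
* (b) $\omega_j(\gamma^\star)\neq\lambda_l(\gamma^\star)-\lambda_k(\gamma^\star)$ for all $(k,l)\ne(0,j)$.

The condition of [7] is the case $\gamma^\star=0$. Countably many nonzero analytic functions have only countably many zeros. Therefore Assumption 4.1 holds if and only if none of the functions $b_j$ and $\omega_j-\lambda_l+\lambda_k$ listed there vanishes identically.

**Theorem 4.2.** *Let Assumption 4.1 hold and let $\delta\in(0,1)$. There is a feedback $U:S\to[0,\delta]$ that stabilizes $\mathcal T$ strongly and almost globally, both in $X_0$ and in $X_1$. Its basin in $X_s$ is $(S\setminus Z)\cap X_s$, where $Z$ is a closed subset of $\{\psi\in S:|\langle\psi,\varphi\rangle|\le\delta\}$.*

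From now on, Assumption 4.1 is in force. Set $L=1+\max_{[0,1]}\|\varphi_0'\|$ and $\varepsilon=1/(8L)$. Since $\lambda_0(0)$ is simple and isolated, we can fix $\bar\gamma\in(0,\delta/L]$ such that
$$
\inf\{|\omega_j(\gamma)|:j\ge1,\ 0\le\gamma\le\bar\gamma\}>0. \tag{4.2}
$$

### 4.2 Observability analysis

The inputs at which (a) or (b) fails may be dense. However, any finite number of modes behaves well at all sufficiently small positive inputs.

**Lemma 4.3.** *There is a sequence $\bar\gamma/2\ge\gamma_0=\gamma_1>\gamma_2>\cdots$ tending to $0$ with the following property. For each compact $J\subset(0,\gamma_1]$ there is $\nu>0$ such that, if $j\ge1$, $k,l\ge0$, $\gamma\in J$ and $\gamma\le\min(\gamma_j,\gamma_k)$, then $|b_j(\gamma)|\ge\nu$, and each of the two functions $\omega_j\pm(\lambda_l-\lambda_k)$ either vanishes identically or has modulus at least $\nu$ at $\gamma$.*

*Proof.* For $N\ge1$, let $\mathcal F_N$ consist of the functions $b_j$ and $\omega_j\pm(\lambda_l-\lambda_k)$, with $1\le j\le N$, $0\le k\le N$ and $l\ge0$, that do not vanish identically. By (4.1), all but finitely many of them have modulus at least $1$ on $[0,\bar\gamma]$. By analyticity, the others have no zero in some interval $(0,\gamma_N]$. We may take $(\gamma_N)$ decreasing to $0$, with $\gamma_1\le\bar\gamma/2$.

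The family $\mathcal F_N$ is then uniformly bounded away from zero on the compact set $J\cap(0,\gamma_N]$, and this set is empty for large $N$. Apply this with $N=\max(j,k)$. ∎

### 4.3 Weak norm and correctors

Consider the following functions of $(\psi,\gamma)$:
$$
z_j=\langle\psi,\varphi_j(\gamma)\rangle,\qquad p_j=|z_j|^2,\qquad \zeta_j=\overline{b_j(\gamma)}\,z_j\bar z_0 .
$$
They satisfy $\mathcal Dp_j=0$ and $\mathcal D\zeta_j=-i\omega_j\zeta_j$. All estimates in this section are for $\|\psi\|\le1$.

For $j\ge1$, fix a smooth function $\alpha_j:\mathbb R\to[0,1]$, equal to $1$ on $[0,\gamma_j/2]$ and to $0$ on $[\gamma_j,\infty)$. Define
$$
\Gamma(\psi,\gamma)=\sum_{j\ge1}\varepsilon_j\alpha_j(\gamma)p_j,\qquad 0\le\gamma\le\gamma_1 .
$$
The weights $\varepsilon_j>0$ are chosen so small that $\sum_j\varepsilon_j\le\varepsilon$ and that $\Gamma$ is $\varepsilon$-Lipschitz in each variable. Thus $\Gamma(\psi,0)$ is a squared weak norm of the component of $\psi$ orthogonal to $\varphi$.

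For $\gamma\in(0,\gamma_1]$, define the finite sums
$$
w=p_0\sum_{j\ge1}\alpha_j\operatorname{Im}\zeta_j,\qquad
a_0=p_0\sum_{j\ge1}\alpha_j|\zeta_j|^2,\qquad
a=p_0\sum_{j\ge1}\varepsilon_j\alpha_j^2|\zeta_j|^2 .
$$
The function $w$ will be the oscillating part of the control. Note that $a\le\varepsilon a_0$.

For a compact $J\subset(0,\gamma_1]$, we write $c_J$ and $C_J$ for positive constants depending only on $J$ and on the objects fixed so far. By Lemma 4.3, $a\ge \nu^2p_0^2\sum_j\varepsilon_j\alpha_j^2p_j$ for $\gamma\in J$. The Cauchy–Schwarz inequality gives $\Gamma^2\le\varepsilon\sum_j\varepsilon_j\alpha_j^2p_j$. Together with the definition of $w$, this yields
$$
a\ge c_J\,p_0^2\,\Gamma^2,\qquad |w|+\|d_\psi w\|\le C_J\,p_0\qquad(\gamma\in J). \tag{4.3}
$$

**Lemma 4.4.** *There are real, phase-invariant $C^1$ functions $\chi,\chi_0$ on $\mathcal H\times(0,\gamma_1]$ such that*
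$$
w\,\mathcal G\Gamma+\mathcal D\chi=-a,\qquad w\,\mathcal Gp_0+\mathcal D\chi_0=a_0. \tag{4.4}
$$
*For $\gamma\in J$, both functions and their differentials in $\psi$ are bounded by $C_Jp_0$, and their derivatives in $\gamma$ are bounded by $C_J$.*

*Proof.* We have the absolutely convergent expansion
$$
\mathcal Gp_k=2\sum_{l\ge0}\operatorname{Im}\big(\langle H_1\varphi_l,\varphi_k\rangle z_l\bar z_k\big).
$$
Along $t\mapsto e^{-itH(\gamma)}\psi$, the product $\operatorname{Im}\zeta_j\cdot\mathcal Gp_k$ is therefore a sum of oscillations with frequencies $\pm\omega_j\pm(\lambda_l-\lambda_k)$. By Assumption 4.1, such a frequency vanishes identically in $\gamma$ only if $\{k,l\}=\{0,j\}$. The corresponding terms of $\mathcal Gp_0$ and $\mathcal Gp_j$ are $2\operatorname{Im}\zeta_j$ and $-2\operatorname{Im}\zeta_j$.

Let $h$ be $w\,\mathcal G\Gamma$ or $w\,\mathcal Gp_0$, and let $\gamma\in J$. By Lemma 4.3, the constant term of $t\mapsto h(e^{-itH(\gamma)}\psi,\gamma)$ is $\bar h=-a$ or $\bar h=a_0$, respectively. All its other frequencies have modulus at least $\nu$.

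Take a real even Schwartz function $\rho$ with $\int\rho=1$, whose Fourier transform is supported in $(-\nu,\nu)$. The function $\vartheta(t)=\mathbf 1_{t>0}-\int_{-\infty}^t\rho$ is odd and rapidly decreasing, and its derivative is the Dirac mass at $0$ minus $\rho$. Set
$$
\chi_h(\psi,\gamma)=\int_{\mathbb R}\vartheta(t)\,h(e^{-itH(\gamma)}\psi,\gamma)\,dt .
$$
Then
$$
\mathcal D\chi_h=-h+\int_{\mathbb R}\rho(t)\,h(e^{-itH(\gamma)}\psi,\gamma)\,dt=-h+\bar h,
$$
which is (4.4). Term by term, $\chi_h$ is the primitive of $\bar h-h$ with zero mean. Hence it does not depend on $\rho$ or on $J$.

By the Dyson expansion, $\gamma\mapsto e^{-itH(\gamma)}$ is smooth in operator norm, with derivative bounded by $|t|\,\|H_1\|$. We may thus differentiate under the integral sign. The bounds follow from (4.3), since $e^{-itH(\gamma)}$ is unitary and preserves $p_0$. ∎

### 4.4 Feedback perturbation and closed-loop system

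For $m\ge0$, set $J_m=[2^{-m-1}\gamma_1,2^{-m}\gamma_1]$. The gain is a positive function $\kappa\in C^1((0,\gamma_1])$ such that
$$
\kappa+|\kappa'|\le\kappa_m\quad\text{on }J_m .
$$
Such a function exists for any positive sequence $(\kappa_m)$: integrate from $0$ a positive continuous function that is at most $\frac12\min_{i\le m}\kappa_i$ on each $J_m$.

Each $\kappa_m$ will be subject to finitely many smallness conditions, and **the constants $c_J,C_J$ never depend on the gain**. We first require that
$$
|\kappa w|\le\gamma,\qquad|\kappa\chi|\le\gamma/2,\qquad|\kappa\chi_0|\le p_0/2, \tag{4.5}
$$
and that the first derivatives of $\kappa w$, $\kappa\chi$ and $\kappa\chi_0$, in $\psi$ and in $\gamma$, be bounded by $\varepsilon$. We extend $\kappa w$ and $\kappa\chi$ by zero at $\gamma=0$.

The function $E=\Gamma+\kappa\chi$ is $2\varepsilon$-Lipschitz in each variable, and $2\varepsilon\le\frac14$. Moreover $E(\psi,0)\ge0$ and $E(\psi,\gamma_1)\le\gamma_1/2$. The equation
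$$
\gamma=E(\psi,\gamma)
$$
therefore has a unique solution $\sigma(\psi)\in[0,\gamma_1)$. The map $\sigma$ is Lipschitz with constant $2\varepsilon/(1-2\varepsilon)\le1/(3L)$. On $S$ it vanishes exactly on $\mathcal T$. By (4.5),
$$
\tfrac12\sigma(\psi)\le\Gamma(\psi,\sigma(\psi))\le\tfrac32\sigma(\psi). \tag{4.6}
$$

We define the feedback and the exceptional set by
$$
U(\psi)=\sigma(\psi)+(\kappa w)(\psi,\sigma(\psi)),\qquad Z=\{\psi\in S:\langle\psi,\varphi_0(\sigma(\psi))\rangle=0\}. \tag{4.7}
$$
The map $U$ is a feedback in the sense of Definition 1.1, and $0\le U\le2\sigma\le\bar\gamma\le\delta$.

## 5 From weak to strong convergence

### 5.1 Well-posedness and decay of the perturbation

The closed-loop system is a Lipschitz perturbation of a unitary group, and it preserves the norm. It thus defines a flow on $S$ for all real times. The circle $\mathcal T$ is invariant, so no other trajectory meets it.

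Along a trajectory, we write $\gamma(t)=\sigma(\psi(t))$ and $u(t)=U(\psi(t))$. The functions of Section 4 are evaluated at $(\psi(t),\gamma(t))$.

**Lemma 5.1.** *If the $\kappa_m$ are small enough, then along every trajectory in $S\setminus\mathcal T$ the functions $\gamma$ and $u$ are $C^1$, and*
$$
-2\kappa a\le\dot\gamma\le-\tfrac13\kappa a,\qquad p_0(t)\ge\tfrac13p_0(0)\qquad(t\ge0). \tag{5.1}
$$
*If moreover $\psi(0)\notin Z$, then $\gamma(t)\to0$ and $p_j(t)\to0$ for every $j\ge1$.*

*Proof.* By (1.2), the map $(t,\gamma)\mapsto E(\psi(t),\gamma)$ is $C^1$ for $\gamma>0$. The implicit function theorem shows that $\gamma(\cdot)$ is $C^1$. Applying (1.2) to $w$ shows that $u$ is $C^1$ too.

Set $P=p_0+\kappa\chi_0$. Since $u-\gamma=\kappa w$, equations (1.2) and (4.4) give
$$
(1-\partial_\gamma E)\,\dot\gamma=-\kappa a+\kappa^2w\,\mathcal G\chi,\qquad
\dot P=\kappa a_0+\kappa^2w\,\mathcal G\chi_0+\partial_\gamma P\,\dot\gamma .
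$$
For $\gamma\in J=J_m$, the two terms containing $\kappa^2$ are bounded by $C_J\kappa_m\kappa p_0^2$. By (4.3) and (4.6),
$$
a\ge c_Jp_0^2. \tag{5.2}
$$
For small $\kappa_m$, these two terms are thus bounded by $\kappa a/2$. The bounds on $\dot\gamma$ follow from $|\partial_\gamma E|\le\frac14$.

Since $|\partial_\gamma P|\le2L$ and $a\le a_0/(8L)$, we obtain
$$
\dot P\ge\kappa\left(a_0-\tfrac12a-4La\right)\ge0 .
$$
By (4.5), $\frac12p_0\le P\le\frac32p_0$, which gives the bound on $p_0$.

Suppose that $\psi(0)\notin Z$, that is, $p_0(0)>0$. If $\gamma$ remained in a compact subset of $(0,\gamma_1]$, then (5.1) and (5.2) would bound $\dot\gamma$ above by a negative constant. Hence $\gamma\to0$. For each $j\ge1$ we eventually have $\alpha_j(\gamma)=1$, and then $\varepsilon_jp_j\le\frac32\gamma$ by (4.6). ∎

So far we have only weak convergence: each mode other than the target empties, but its mass might move to higher and higher levels.

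### 5.2 High-energy tails

For $u\in[0,\bar\gamma]$, $s\in\{0,1\}$ and an integer $n\ge1$, define
$$
K=H(u)-\lambda_0(u),\qquad R_n=(K+in)^{-1},\qquad M^s_n=K^{s+1}R_n .
$$
Primes denote derivatives in $u$, so that $K'=H_1-\lambda_0'(u)$ is bounded. We measure the part of $\psi$ above the energy $n$ by
$$
F^s_n(\psi,u)=\|M^s_n\psi\|^2=\sum_{j\ge1}f_n(\omega_j(u))\,|\langle\psi,\varphi_j(u)\rangle|^2,\qquad f_n(\omega)=\frac{\omega^{2s+2}}{\omega^2+n^2}.
$$
Set
$$
Q^s_n=\partial_uF^s_n=2\operatorname{Re}\langle (M^s_n)'\psi,M^s_n\psi\rangle .
$$
We drop the index $s$ when it is fixed. Let $\Pi_N(\gamma)$ be the orthogonal projection onto the span of $\varphi_0(\gamma),\dots,\varphi_N(\gamma)$.

**Lemma 5.2.** *Let $s\in\{0,1\}$.*

1. *There is $C_0$ such that $|Q_n(\psi,u)|\le C_0\|\psi\|_s^2$ for all $n$, $u$ and $\psi$.*
2. *For every $\eta>0$ there are $N$ and $r>0$ such that, for all $n$, all $\psi\in X_s$ and all $u,\gamma\in[0,\bar\gamma]$ with $|u-\gamma|\le r$,*
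$$
|Q_n(\psi,u)-Q_n(\Pi_N(\gamma)\psi,\gamma)|\le\eta\|\psi\|_s^2 .
$$
3. *If $u\in C^1(\mathbb R_+,[0,\bar\gamma])$ and $\psi(0)\in S\cap X_s$, then the solution of (1.1) belongs to $C^0(\mathbb R_+,X_s)$, and*
$$
\frac d{dt}F_n(\psi,u)=\dot u\,Q_n(\psi,u). \tag{5.3}
$$

*Proof.* From $M_n^0=I-inR_n$ and $M_n^1=K-inM_n^0$, we get
$$
(M_n^0)'=inR_nK'R_n,\qquad (M_n^1)'=K'-(inR_n)K'(inR_n). \tag{5.4}
$$
Since $\|nR_n\|\le1$, the operators $M_n'$ and $M_n''$ are bounded on $\mathcal H$ uniformly in $n$ and $u$. The operators $M_n:X_s\to\mathcal H$ are uniformly bounded as well. This proves the first statement.

Each $M_n':X_s\to\mathcal H$ is compact, and its norm tends to $0$ as $n\to\infty$, uniformly in $u$. For $s=0$, this holds because $R_n$ is compact and $\|R_n\|\le1/n$. For $s=1$, it holds because $X_1$ embeds compactly in $\mathcal H$ and $inR_n\to I$ strongly, uniformly in $u$. Consequently, the norm of $Q_n$ as a form on $X_s$ tends to $0$, uniformly in $u$. Moreover, for fixed $n$, we have $Q_n(\psi_i,u_i)\to Q_n(\psi,u)$ whenever $\psi_i\rightharpoonup\psi$ in $X_s$ and $u_i\to u$.

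Suppose that the second statement fails for some $\eta$, along sequences $N_i\to\infty$, $u^{(i)}-\gamma^{(i)}\to0$, $\|\psi_i\|_s=1$ and $n_i$. The projections $\Pi_N(\gamma)$ are uniformly bounded on $X_s$, so $(n_i)$ must be bounded. After extraction, $n_i=n$ is constant, $\gamma^{(i)}\to\gamma$ and $\psi_i\rightharpoonup\psi$ in $X_s$. Testing against $\varphi_j(\gamma^{(i)})$, which tends to $\varphi_j(\gamma)$, shows that $\Pi_{N_i}(\gamma^{(i)})\psi_i\rightharpoonup\psi$ as well. Both terms of the difference then tend to $Q_n(\psi,\gamma)$, a contradiction.

For $s=0$, identity (5.3) follows from (1.2) with $\gamma=u(t)$, since $\mathcal DF_n^0=0$.

Now let $\psi(0)\in X_1$. The identity for $s=0$ and (5.4) give
$$
\|nM_n^0\psi(t)\|\le\|K\psi(0)\|+2\|H_1\|\int_0^t|\dot u| .
$$
Letting $n\to\infty$ shows that $\psi(t)$ belongs to $X_1$ and is locally bounded there. Multiply (5.3) for $s=0$ by $n^2$, integrate, and apply dominated convergence:
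$$
\|K\psi(t)\|^2=\|K\psi(0)\|^2+\int_0^t2\dot u\operatorname{Re}\langle K'\psi,K\psi\rangle .
$$
Thus $K\psi$ is weakly continuous and has continuous norm, so $\psi\in C^0(\mathbb R_+,X_1)$. Finally, (5.3) for $s=1$ follows from $F_n^1=\|K\psi\|^2-n^2F_n^0$. ∎

### 5.3 Passage through resonances

The next lemma shows that all the tails are almost non-increasing at once. Write $F_n(t)=F_n(\psi(t),u(t))$.

**Lemma 5.3.** *If the $\kappa_m$ are small enough, the following holds for $s\in\{0,1\}$. Consider a closed-loop trajectory in $(S\setminus\mathcal T)\cap X_s$ such that $p_0\ge\gamma$ on $[t_0,t_1]$. Then, for all $n\ge1$,*
$$
F_n(t_1)\le F_n(t_0)+(C_0+2)\,\gamma(t_0)\max_{[t_0,t_1]}\|\psi\|_s^2 . \tag{5.5}
$$

*Proof.* Set $B=\max_{[t_0,t_1]}\|\psi\|_s^2\ge1$. The function $\gamma$ is decreasing, and the intervals $J_m$ that meet $(0,\gamma(t_0)]$ have total length at most $2\gamma(t_0)$. By splitting the time interval, it suffices to treat the case where $\gamma$ stays in a single interval $J=J_m$, and to prove that
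$$
F_n(t_1)-F_n(t_0)\le\big(C_0(\gamma(t_0)-\gamma(t_1))+|J|\big)B . \tag{5.6}
$$
All time integrals below are over $[t_0,t_1]$. By (5.1), (5.2) and $p_0\ge\gamma$,
$$
c_J\kappa\le-\dot\gamma\le C_J\kappa,\qquad\text{hence}\qquad\int\kappa\,dt\le C_J . \tag{5.7}
$$

**Step 1: Reduction to finitely many modes.** Differentiating $u=\gamma+\kappa w$ gives
$$
\dot u=\dot\gamma+\kappa\,\mathcal Dw+\big(\kappa^2w\,\mathcal Gw+\dot\gamma\,\partial_\gamma(\kappa w)\big).
$$
The term in parentheses is bounded by $C_J\kappa_m\kappa$. Let $\eta>0$, and take $N$ and $r$ from Lemma 5.2. If $\kappa_m$ is small, then $|u-\gamma|\le r$. Equations (5.3) and (5.7) now yield
$$
F_n(t_1)-F_n(t_0)\le C_0\big(\gamma(t_0)-\gamma(t_1)\big)B+C_J(\eta+\kappa_m)B+\int\kappa\,\mathcal Dw\;Q_n(\Pi_N\psi,\gamma)\,dt . \tag{5.8}
$$
We fix $\eta$ so that $C_J\eta\le|J|/4$, which fixes $N$. We also require $C_J\kappa_m\le|J|/4$.

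**Step 2: The non-oscillating terms are nonpositive.** We have
$$
\mathcal Dw=-p_0\sum_j\alpha_j\omega_j\operatorname{Re}\zeta_j,\qquad Q_n(\Pi_N\psi,\gamma)=\sum_{k,l\le N}q_{kl}\,z_l\bar z_k,
$$
where
$$
q_{kl}=\langle M_n'\varphi_l,M_n\varphi_k\rangle+\langle M_n\varphi_l,M_n'\varphi_k\rangle .
$$
Since $M_n\varphi_k=\omega_k^{s+1}(\omega_k+in)^{-1}\varphi_k$, the functions $q_{kl}$ are bounded in $C^1(J)$ uniformly in $n$.

The product $\mathcal Dw\,Q_n(\Pi_N\psi,\gamma)$ is the finite sum, over $j,k,l$, of the terms $\operatorname{Re}(c\mu)$, where
$$
c=-\alpha_j\omega_j\bar b_j\,q_{kl},\qquad \mu=p_0\,z_j\bar z_0\,z_l\bar z_k .
$$
They satisfy $\mathcal D\mu=-i\Delta\mu$, with $\Delta=\omega_j+\lambda_l-\lambda_k$. By Assumption 4.1, $\Delta$ vanishes identically only if $(k,l)=(j,0)$.

Now $M_n\varphi_0=0$, and (5.4) gives $M_n'\varphi_0=K^sR_nK'\varphi_0$. Therefore $q_{j0}=f_n(\omega_j)\,b_j/\omega_j$. For $(k,l)=(j,0)$ we conclude that
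$$
c\mu=-\alpha_j\,f_n(\omega_j)\,p_0\,|\zeta_j|^2\le0 .
$$

**Step 3: The other terms have small integrals.** Suppose that $\Delta\not\equiv0$. In this step, constants may depend on $J$ and $N$, but not on $n$, on the gain or on the trajectory. Along the trajectory,
$$
\dot z_k=-i\lambda_kz_k-i\kappa w\langle H_1\psi,\varphi_k\rangle+\dot\gamma\langle\psi,\varphi_k'\rangle,
$$
so that $|\dot\mu+i\Delta\mu|\le C\kappa$. For $\tau>0$, it follows from (5.7) that
$$
\left|\frac d{dt}\Big(\frac{\kappa c\mu}{\tau+i\Delta}\Big)+\kappa c\mu-\frac{\tau\,\kappa c\mu}{\tau+i\Delta}\right|\le C_\tau\kappa_m\kappa .
$$
Integrate this inequality, using $\kappa\,dt\le C\,|d\gamma|$ from (5.7):
$$
\left|\int\kappa c\mu\,dt\right|\le C_\tau\kappa_m+C\int_J\frac{\tau}{|\tau+i\Delta(\gamma)|}\,d\gamma ,
$$
where $C$ does not depend on $\tau$. The analytic function $\Delta$ has finitely many zeros in $J$. By dominated convergence, the last integral tends to $0$ with $\tau$.

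There are finitely many terms. We can thus choose first $\tau$, and then $\kappa_m$, so that their total contribution to (5.8) is at most $|J|/2$. This proves (5.6). ∎

### 5.4 Proof of Theorem 4.2

Choose $(\kappa_m)$ satisfying the conditions of Section 4.4 and of Lemmas 5.1 and 5.3, for both values of $s$. Define $U$ and $Z$ by (4.7). Item 1 of Definition 1.1 is obvious on $\mathcal T$, and elsewhere it follows from Lemmas 5.1 and 5.2.

By (4.2), $F_1(\psi,u)$ is equivalent to $\|\psi-\langle\psi,\varphi_0(u)\rangle\varphi_0(u)\|_s^2$, uniformly in $u\in[0,\bar\gamma]$. The eigenvalue equation also gives $\|\varphi_0(u)-\varphi\|_1\le Cu$. Hence, on $S\cap X_s$,
$$
\|\psi\|_s^2\le C(1+F_1),\qquad d_s(\psi)\le C(\sqrt{F_1}+u),\qquad \sqrt{F_1}\le C(d_s(\psi)+u). \tag{5.9}
$$
Insert the first inequality into (5.5) with $n=1$. When $\gamma(t_0)$ is small, the maximum of $F_1$ over $[t_0,t_1]$ can be absorbed into the left-hand side. So there is $\gamma^\flat>0$ such that, if $\gamma(t_0)\le\gamma^\flat$ and $p_0\ge\gamma$ on $[t_0,\infty)$, then
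$$
\sup_{t\ge t_0}F_1(t)\le2F_1(t_0)+C\gamma(t_0). \tag{5.10}
$$

#### 5.4.1 Stability

Let $d=d_s(\psi(0))$ be positive and small. Then $\gamma(0)\le d$, $u(0)\le2d$, $F_1(0)\le Cd^2$ and $p_0(0)\ge\frac12$. By Lemma 5.1, $p_0(t)\ge\frac16\ge\gamma(t)$ and $u(t)\le2d$ for all $t\ge0$. Thus (5.10) applies with $t_0=0$, and (5.9) gives
$$
d_s(\psi(t))\le C\sqrt d\qquad\text{for all }t\ge0 .
$$

#### 5.4.2 Attractivity

**Step 1: Convergence outside $Z$.** Let $\psi(0)\in S\cap X_s$ lie outside $Z\cup\mathcal T$. By Lemma 5.1, $\gamma\to0$ while $p_0$ stays bounded below. Hence (5.5) and (5.10) apply for all large $t_0$. In particular, $B=\sup_{t\ge0}\|\psi(t)\|_s^2$ is finite.

Let $\eta>0$. Choose such a $t_0$ with $(C_0+2)\gamma(t_0)B\le\eta$. Since $\psi(t_0)\in X_s$, dominated convergence provides $n$ such that $F_n(t_0)\le\eta$. By (5.5), $F_n(t)\le2\eta$ for all $t\ge t_0$.

As $f_1(\omega)\le2f_n(\omega)$ for $|\omega|\ge n$, we obtain
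$$
F_1(t)\le4\eta+\sum_{j\ge1,\ |\omega_j(u(t))|<n}f_1(\omega_j(u(t)))\,|\langle\psi(t),\varphi_j(u(t))\rangle|^2 .
$$
By (4.1), the indices in this sum belong to a fixed finite set. Each term tends to $0$, because $p_j$, $\gamma$ and $u$ do. Since $\eta$ is arbitrary, $F_1(t)\to0$. By (5.9), $d_s(\psi(t))\to0$.

**Step 2: The basin is open and dense.** The set $Z$ is closed, and every $\psi\in Z$ satisfies $|\langle\psi,\varphi\rangle|\le L\bar\gamma\le\delta$.

The functions $w$ and $\chi$ vanish where $p_0=0$. So for $\psi\in Z$, the curve $t\mapsto e^{-itH(\sigma(\psi))}\psi$ keeps $\sigma$ constant, solves the closed-loop system and stays in $Z$. The basin in $X_s$ is therefore exactly $(S\setminus Z)\cap X_s$, which is open in $S\cap X_s$ and contains $\mathcal T$.

Finally, for $\psi\in Z\cap X_s$, set $\psi_\tau=\psi\cos\tau+\varphi_0(\sigma(\psi))\sin\tau$. Then $\psi_\tau\in S$, $\|\psi_\tau-\psi\|\le\tau$ for $\tau>0$, and $\psi_\tau\to\psi$ in $X_s$ as $\tau\to0$. Since $\sigma$ is $\frac1{3L}$-Lipschitz,
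$$
|\langle\psi_\tau,\varphi_0(\sigma(\psi_\tau))\rangle|\ge\sin\tau-\tau/3>0
$$
for small $\tau>0$. Hence the basin is dense, and Theorem 4.2 is proved. ∎

## 6 Applications

### 6.1 Back to the square well

*Proof of Theorem 3.1.* We check Assumption 4.1. The eigenvalues of $H(\gamma)$ are simple for every $\gamma$, so the analytic branches never cross. In this proof we number them increasingly from $1$. We take the eigenfunctions real, and primes denote derivatives in $x$.

Integrating $(\varphi_k'\varphi_l')'$ with the help of the eigenvalue equations gives
$$
[\varphi_k'\varphi_l']_0^1=-\gamma\delta_{kl}+(\lambda_l-\lambda_k)\int_0^1\varphi_k\varphi_l' .
$$
Integration by parts also gives $(\lambda_l-\lambda_k)\int_0^1x\varphi_k\varphi_l=2\int_0^1\varphi_k\varphi_l'$. Hence
$$
\varphi_k'(1)\varphi_l'(1)-\varphi_k'(0)\varphi_l'(0)=-\gamma\delta_{kl}+\tfrac12(\lambda_l-\lambda_k)^2\langle H_1\varphi_k,\varphi_l\rangle .
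$$
For $\gamma>0$, the case $k=l$ shows that $|\varphi_k'(1)|<|\varphi_k'(0)|$ for every $k$. The left-hand side is then nonzero for $k\ne l$ as well. This proves (a).

For (b), we use the classical expansion exploited in [4, 6] and recalled in Appendix A:
$$
\lambda_k(\gamma)=\pi^2k^2+\frac{\gamma^2}{48}\Big(\frac1{\pi^2k^2}-\frac{15}{\pi^4k^4}\Big)+O(\gamma^3). \tag{6.1}
$$
Let $m$ be the index of the target, and suppose that $\lambda_j-\lambda_m\equiv\lambda_l-\lambda_k$ with $j\ne m$. Since $\pi^2$ is irrational, (6.1) implies
$$
j^2-m^2=l^2-k^2,\qquad j^{-2}-m^{-2}=l^{-2}-k^{-2}.
$$
Dividing the first equality by the second gives $jm=lk$. Together with the first equality, this forces $(k,l)=(m,j)$. ∎

### 6.2 Generic dipole moments

Theorem 4.2 allows $H_0$ to have multiple eigenvalues, as on a disc or a square. In such cases the condition of [7] fails for every dipole moment.

**Corollary 6.1.** *Let $\Omega\subset\mathbb R^d$ be a smooth bounded connected domain, let $V\in L^\infty(\Omega,\mathbb R)$, and let $H_0=-\Delta+V$ with Dirichlet conditions. Let $\varphi$ be the ground state, or any eigenstate with a simple eigenvalue. For all $W$ in a residual subset of $L^\infty(\Omega,\mathbb R)$, the conclusion of Theorem 4.2 holds with $H_1=W$.*

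*Proof.* Mason and Sigalotti [17] prove that, for a residual set of potentials in $L^\infty(\Omega,\mathbb R)$, the Dirichlet eigenvalues are linearly independent over $\mathbb Q$. Applied to $V+W$, this gives (b) at $\gamma=1$ for a residual set of $W$. By the remark following Assumption 4.1, it remains to obtain (a) at $\gamma=0$.

Take $\varphi$ real. Let $\mathcal E\perp\varphi$ be a real eigenspace of $H_0$, of dimension $r$, with orthogonal projection $\Pi$. Set $T=\Pi W|_{\mathcal E}$ and $y=\Pi(W\varphi)$. By first-order perturbation theory, the vectors $\varphi_j(0)$ lying in the complexification of $\mathcal E$ are eigenvectors of $T$, and $b_j(0)=\langle y,\varphi_j(0)\rangle$. These numbers are all nonzero as soon as
$$
\det(y,Ty,\dots,T^{r-1}y)\ne0 .
$$
This determinant is a continuous polynomial in $W$, and there are countably many eigenspaces. It thus suffices to show that it does not vanish identically. Since eigenfunctions are continuous in $\Omega$, we may test it on a linear combination of Dirac masses.

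We construct points $x_i$, orthonormal vectors $v_i\in\mathcal E$ and numbers $\beta_i\neq0$ by induction on $i\le r$. Let $\mathcal E_i$ be the subspace of $\mathcal E$ consisting of the functions that vanish at $x_1,\dots,x_{i-1}$. It has dimension $r-i+1$. The function $g_i=\varphi-\sum_{k<i}\beta_kv_k$ is nonzero. By unique continuation, there is a point $x_i$ at which both $g_i$ and some element of $\mathcal E_i$ are nonzero. Let $v_i$ be a unit vector of $\mathcal E_i$ orthogonal to $\mathcal E_{i+1}$, and set $\beta_i=g_i(x_i)/v_i(x_i)$.

The function $f=\sum_i\beta_iv_i$ agrees with $\varphi$ at every $x_i$. For $W=\sum_it^i\delta_{x_i}$ with $t>0$, we therefore have $y=Tf$. As $t\to0$, the min-max principle shows that the $i$-th largest eigenvalue of $T$ is of order $t^i$. The points $x_k$ with $k>i$ contribute $O(t^{i+1})$ to $T$. Hence the span of the first $i$ eigenvectors tends to $\operatorname{span}(v_1,\dots,v_i)$, and the $i$-th eigenvector tends to $\pm v_i$.

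For small $t$, the map $T$ is thus invertible with simple spectrum, and $f$ has a nonzero component along each of its eigenvectors. So $y$ is cyclic for $T$, and the determinant is nonzero. ∎

## 7 Conclusion

Perturbing a feedback by a weak norm restores observability, and by itself it leads to weak convergence. We have shown that, once this perturbation is strictly monotone, the gain can be scheduled on it so as to control all the high-energy tails together. The outcome is a single time-invariant feedback that stabilizes an eigenstate in the norms of $L^2$ and $H^2$, with an open and dense basin.

Some questions are not answered here. Assumption 4.1 is sufficient, and we do not know whether approximate controllability alone implies the conclusion of Theorem 4.2. The bounds $\kappa_m$ come from a compactness argument and are not explicit. Finally, the proof uses both the boundedness of $H_1$ and the discreteness of the spectrum, so it does not cover the decaying potentials of [18].

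## A The expansion (6.1)

Set $\xi=x-\frac12$, $\beta=k\pi$ and $\phi=\sqrt2\sin(\beta x)$. The first-order coefficient of $\lambda_k$ is $\int_0^1\xi\phi^2=0$. The function
$$
\phi_1=\frac{\xi\phi-(\xi^2-\frac14)\phi'}{4\beta^2}
$$
vanishes at $0$ and $1$, and it solves $-\phi_1''-\beta^2\phi_1=-\xi\phi$. Since $\int_0^1\xi^2\phi^2=\frac1{12}-\frac1{2\beta^2}$, the second-order coefficient is
$$
\int_0^1\xi\phi\phi_1=\frac1{4\beta^2}\Big(\frac52\int_0^1\xi^2\phi^2-\frac18\Big)=\frac{\beta^2-15}{48\beta^4}.
$$
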